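# Equilibrium fluctuations of nongradient lattice gases without a spectral gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the equilibrium density fluctuations of reversible lattice gases on $\mathbb Z^d$. For systems that are not of gradient type, the known derivations of the scaling limit rest on a diffusive spectral gap estimate, which can fail when jump rates vanish or phases coexist. We prove convergence to the Ornstein–Uhlenbeck process with Green–Kubo diffusion matrix without any such estimate. We assume a polynomial mixing bound, in mean, for the one Gibbs state under consideration. We also assume a finite $d$-th moment for the size of the region that must be rearranged to exchange two neighbouring sites. The result covers the Kob–Andersen models at every density, and Kawasaki dynamics in the plus and minus states of the Ising model everywhere except at the critical point. The proof treats the Dirichlet form as a degenerate discrete energy and homogenizes it by a gluing construction along random boundaries.

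## 1 Introduction

On diffusive scales, the density fluctuations of a reversible lattice gas in equilibrium are expected to solve a linear stochastic heat equation, whose diffusion matrix is given by the Green–Kubo formula. This conjecture is discussed in [26, Part II, Chapters 2 and 7]. It is well understood for gradient systems and for systems with a diffusive spectral gap. Two standard models lie outside this theory. One is Kawasaki dynamics for the Ising model below the critical temperature. The other is the Kob–Andersen model of a glass-forming liquid [17], in which a particle can move only if it has enough empty neighbours.

We consider particles on $\mathbb Z^d$, at most one per site. The occupation variables at the ends of a bond $b$ are exchanged at a local rate $c_b(\eta)\ge0$, reversibly with respect to a Gibbs measure $\mu$ of density $\rho$. Theorem 3.1 shows that the fields
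$$Y^\varepsilon_t(g)=\varepsilon^{d/2}\sum_xg(\varepsilon x)\big(\eta_x(t/\varepsilon^2)-\rho\big)\tag{1.1}$$
have the conjectured limit under a mixing condition on $\mu$ and a moment condition on the degeneracy of the rates. Corollary 3.2 applies this to both models above.

The strategy comes from the work of Neukamm, Schäffner and Schlömerkemper [23] on discrete energies with degenerate random weights. They compare a sequence of bounded energy with a cell formula by cutting it off and averaging over the position of the cut, following De Giorgi [6]. The resulting error involves the function rather than its gradient. They control it by an ergodic two-scale argument, so that moment bounds can replace uniform ellipticity. They also bypass weak edges along paths.

We carry out this programme for the Dirichlet form of the lattice gas, which is an energy for functions of infinitely many variables. As in Varadhan's method [29], the cutoff is a conditional expectation. The new point is that we condition on random sets with *rough* boundaries. After averaging, the cost of the cutoff is then bounded by a sum of squared martingale increments, and hence by the $L^2$ norm of the function.

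Earlier results mainly concern two situations.

1. *Gradient systems*, in which the current is a lattice derivative of a local function. See [7, 26], and [11] for a gradient model with vanishing rates.
2. *Nongradient systems with a spectral gap* of order $n^{-2}$ in boxes of side $n$. The method is due to Varadhan [29] and Quastel [24], and it was applied to equilibrium fluctuations in [4, 9, 20]. Varadhan and Yau [30] extended the method to Gibbs measures under strong mixing conditions. Quantitative homogenization for uniformly elliptic particle systems is developed in [10, 12].

For the planar Ising model at low temperature the uniform gap estimate is false [3]. The Kob–Andersen dynamics in a closed box is reducible even at fixed particle number. For that model, ergodicity in infinite volume [28], diffusivity of a tagged particle [2] and diffusive relaxation with reservoirs [21] are known. The closest result is by Shapira [25]. He shows that the Green–Kubo coefficient is positive, and derives the hydrodynamic equation when forbidden jumps are given a small positive rate that is removed after the scaling limit.

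To our knowledge, the following are new:

- a general fluctuation theorem for nongradient lattice gases that uses no finite-volume spectral gap;
- the scaling limit of the density fluctuations in the Kob–Andersen models, with the constraints left intact;
- the same limit for Ising Kawasaki dynamics with general rates below the critical temperature, including the two pure phases at zero field.

Section 2 introduces the model and the assumptions. Section 3 contains the results and the statements from which they follow. These are proved in Section 4, except for some standard consequences of mixing, which are in Appendix A.

### Notation

- $|x|$ is the maximum norm and $B_n=\{x\in\mathbb Z^d:|x|\le n\}$.
- $\Omega=\{0,1\}^{\mathbb Z^d}$ and $(\tau_xf)(\eta)=f(\eta_{\cdot+x})$. A function is *local* if it depends on finitely many sites.
- $\mathbb E$, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\mu)$. We write $\mathbb E_S$ for the conditional expectation given $(\eta_x)_{x\in S}$, and $\bar f=f-\mathbb Ef$.
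- For a bond $b=\{x,x+e_i\}$ we put $x_b=x$. We set $b_i=\{0,e_i\}$.
- $\eta^b$ is $\eta$ with the two values on $b$ exchanged, and $\nabla_bf(\eta)=f(\eta^b)-f(\eta)$. The function $\pi_xf$ is $f$ evaluated after flipping $\eta_x$.
- $\mathcal S$ is the Schwartz space on $\mathbb R^d$.

## 2 Setting of the problem

**The equilibrium state.** Let $\mu$ be a translation invariant Gibbs measure on $\Omega$ for a real-valued, translation invariant interaction of finite range. The chemical potential is part of the interaction, and $\rho=\mathbb E\eta_0$. The function
$$p_x=\mu(\eta_x=1\mid\eta_y,\ y\ne x)$$
is local, with values in $(0,1)$. Flips and exchanges therefore have bounded local Radon–Nikodym derivatives, and $\pi_x$, $\nabla_b$ are bounded on $L^2(\mu)$.

**The dynamics.** Let $c_1,\dots,c_d\ge0$ be local functions and $c_{x+b_i}=\tau_xc_i$. We assume detailed balance: $\mathbb E[c_b\nabla_bf]=0$ for all bonds $b$ and all local $f$. Then
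$$L=\sum_bc_b\nabla_b=-\sum_bD_b^*D_b,\qquad D_b:=(c_b/2)^{1/2}\nabla_b,$$
generates a Feller process $\eta(t)$ that is reversible for $\mu$, and local functions form a core [19]. The process is always started from $\mu$.

Fix $r\ge1$ such that $c_b$ and the Radon–Nikodym derivative of the exchange on $b$ depend only on the sites in $N_b:=x_b+B_r$. If $N_b\subset S$, both $D_b$ and $D_b^*$ preserve the range of $\mathbb E_S$. Hence
$$D_b\mathbb E_S=\mathbb E_SD_b\quad\text{if }N_b\subset S,\qquad D_b\mathbb E_S=0\quad\text{if }N_b\cap S=\emptyset.\tag{2.1}$$
In the remaining case we say that $S$ *cuts* $N_b$.

**Energy and cell formula.** For $F\in L^2(\mu)$ let
$$E_\varepsilon(F)=\varepsilon^{-2}\sum_b\|D_bF\|^2.$$
On the domain of $L$ this equals $-\varepsilon^{-2}\langle F,LF\rangle$.

Let $\mathbb L=L^2(\mu)^d$. For $J\in\mathbb L$ write $J_{x+b_i}=\tau_xJ_i$. For $p\in\mathbb R^d$ and local $f$ define $j_p,\Gamma f\in\mathbb L$ by
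$$(j_p)_i=\sum_x(p\cdot x)D_{b_i}\eta_x,\qquad(\Gamma f)_i=\sum_xD_{b_i}\tau_xf.$$
Both sums are finite. The conductivity $\sigma$, a symmetric nonnegative matrix, and the compressibility $\chi$ are given by
$$p\cdot\sigma p=\inf_{f\text{ local}}\|j_p+\Gamma f\|_{\mathbb L}^2,\qquad\chi=\sum_x\operatorname{Cov}(\eta_0,\eta_x).\tag{2.2}$$
The first identity is the variational form of the Green–Kubo formula [26].

**Mixing and moment conditions.**

**Assumption 2.1.** There are $\alpha>2d$ and $C<\infty$ such that
$$\mathbb E\big|\mathbb E_S\eta_0-\mathbb E_{S\cap B_n}\eta_0\big|\le Cn^{-\alpha}\qquad\text{for all }S\subset\mathbb Z^d,\ n\ge1.$$

The conditioning values here are sampled from $\mu$. In particular, the assumption does not force uniqueness of the Gibbs measure.

Let $R_i(\eta)$ be the least $n$ such that $\eta$ can be turned into $\eta^{b_i}$ by finitely many exchanges on bonds in $B_n$, each having positive rate when it is performed. If there is no such $n$, put $R_i=\infty$.

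**Assumption 2.2.** $\mathbb E[R_i^d]<\infty$ for $i=1,\dots,d$.

For strictly positive rates we have $R_i\le1$.

**Examples.** Let $d\ge2$.

- *Kob–Andersen models.* Fix $2\le m\le d$. Put $c_b=1$ if each end of $b$ has at least $m-1$ empty neighbours outside $b$, and $c_b=0$ otherwise. Every Bernoulli product measure is reversible.
- *Ising Kawasaki dynamics.* The spins $s_x=2\eta_x-1$ have formal weight $\exp(\beta\sum_{x\sim y}s_xs_y+h\sum_xs_x)$ with $\beta\ge0$. The measure $\mu$ is the plus or the minus state $\mu^\pm_{\beta,h}$. The rates are any strictly positive local rates in detailed balance, for instance the Metropolis rates.

## 3 Main result

**Theorem 3.1.** *Under Assumptions 2.1 and 2.2 we have $0<\chi<\infty$. Put $A=\chi^{-1}\nabla\cdot\sigma\nabla$. For every $T<\infty$, the fields (1.1) converge in law in $D([0,T],\mathcal S')$, as $\varepsilon\downarrow0$, to the continuous centred Gaussian process $Y$ with*
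$$\operatorname{Cov}\big(Y_t(g),Y_s(g')\big)=\chi\int_{\mathbb R^d}g\,e^{|t-s|A}g'.$$

Thus $Y$ is a stationary solution of $\partial_tY=AY+\nabla\cdot(\sqrt{2\sigma}\,\dot W)$, where $\dot W$ is a vector space-time white noise.

**Corollary 3.2.** *Let $d\ge2$. The conclusion of Theorem 3.1 holds*

*(a) for the Kob–Andersen model with any $2\le m\le d$, at every density $\rho\in(0,1)$;*

*(b) for Ising Kawasaki dynamics in the states $\mu^\pm_{\beta,h}$, for all $(\beta,h)\ne(\beta_c,0)$.*

**Remark 1 (Nondegeneracy).** The matrix $\sigma$ is positive definite in case (a) by [25], and for strictly positive rates by [27]. The proofs below do not use this.

**Remark 2 (Scope).** At the Ising critical point $\chi=\infty$, so that point has to be excluded. For $m>d$ an occupied cube of side two never moves, and Assumption 2.2 fails. Our results concern equilibrium. We do not prove the nonlinear hydrodynamic limit for either model.

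### 3.1 Outline of the proof of Theorem 3.1

Both assumptions are in force from now on. For local $f,f'$ and $g\in\mathcal S$ put
$$Y_\varepsilon(f,g)=\varepsilon^{d/2}\sum_xg(\varepsilon x)\tau_x\bar f,\qquad Y_\varepsilon(g)=Y_\varepsilon(\eta_0,g),\qquad\langle\!\langle f,f'\rangle\!\rangle=\sum_x\operatorname{Cov}(f,\tau_xf').$$

**Lemma 3.3 (Mixing).** *Let $f$ depend only on the finite set $\Delta$, and let $n\ge1$.*

*(a) If $S\subset S'$ and $\operatorname{dist}(\Delta,S'\setminus S)>n$, then $\mathbb E|\mathbb E_{S'}f-\mathbb E_Sf|\le C|\Delta|n^{-\alpha}\|f\|_\infty$.*

*(b) If $f'$ depends only on sites at distance more than $n$ from $\Delta$, then $|\operatorname{Cov}(f,f')|\le C|\Delta|n^{-\alpha}\|f\|_\infty\|f'\|_\infty$.*

*(c) We have $\|\sum_xa_x\tau_x\bar f\|^2\le C_f\sum_xa_x^2$. For local $f'$ and $g,g'\in\mathcal S$,*
$$\langle Y_\varepsilon(f,g),Y_\varepsilon(f',g')\rangle\to\langle\!\langle f,f'\rangle\!\rangle\int gg'.$$

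*(d) $Y_\varepsilon(g)$ converges in law to a centred Gaussian variable of variance $\chi\int g^2$.*

Let $(F_\varepsilon)$ be bounded in $L^2(\mu)$, where $\varepsilon\downarrow0$ along a sequence. We say that it has *profile* $u\in L^2(\mathbb R^d)$ if
$$\langle F_\varepsilon,Y_\varepsilon(g)\rangle\to\chi\int ug\qquad\text{for all }g\in\mathcal S.$$
It has *bounded energy* if $\sup_\varepsilon E_\varepsilon(F_\varepsilon)<\infty$.

The next lemma is a form of the Boltzmann–Gibbs principle, cf. [7]. It takes the place of the ergodic theorem in [23], and it is the only place where the moment condition is used.

**Lemma 3.4 (Averaging).** *We have $\chi>0$. Let $(F_\varepsilon)$ have bounded energy and profile $u$. Let $f$ be local, and suppose that the step functions $X\mapsto a^\varepsilon_{\lfloor X/\varepsilon\rfloor}$ converge to $a$ in $L^2(\mathbb R^d)$. Then*
$$\Big\langle F_\varepsilon,\ \varepsilon^{d/2}\sum_xa^\varepsilon_x\tau_x\bar f\Big\rangle\to\langle\!\langle f,\eta_0\rangle\!\rangle\int ua.$$

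By Lemma 3.3(c), a diagonal argument and Riesz's theorem, every bounded sequence has a subsequence with a profile $u$. Along that subsequence,
$$\liminf_{\varepsilon\downarrow0}\|F_\varepsilon\|^2\ge\chi\int u^2.\tag{3.1}$$

We now describe the gluing construction. Let $g\in C_c^\infty(\mathbb R^d)$ be nonnegative, and suppose that $\{g>0\}$ is an open ball $U$. Let $U'$ be the concentric ball with twice the radius. Put
$$K=\mathbb Z^d\cap\varepsilon^{-1}U',\qquad h_x=g(\varepsilon x)/\varepsilon.$$
Let $(\xi_x)_{x\in K}$ be independent auxiliary variables with density $\varphi(t)=\frac12e^{-|t|}$. We write $\mathbf P,\mathbf E$ for their law and expectation. Define the random level sets
$$S_s=\{x\in K:\ h_x+\xi_x>s\},\qquad s\in\mathbb R.$$
In the next two lemmas $\varepsilon$ is small and the constants may depend on $g$.

**Lemma 3.5 (Gluing I).** *For every bond $b$ and every $s>0$,*
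$$\mathbf P(S_s\text{ cuts }N_b)\le C\varphi(s-h_{x_b}).\tag{3.2}$$
*For every $F\in L^2(\mu)$,*
$$\sum_b\mathbf E\int_0^\infty\mathbf 1_{\{S_s\text{ cuts }N_b\}}\|D_b\mathbb E_{S_s}F\|^2\,ds\le C\|F\|^2.\tag{3.3}$$

The error produced by the cutoff, tested against $J\in\mathbb L$, is
$$\mathcal B_\varepsilon(J,F)=\varepsilon^{d/2}\sum_b\mathbf E\int_0^\infty\mathbf 1_{\{S_s\text{ cuts }N_b\}}\langle J_b,D_b\mathbb E_{S_s}F\rangle\,ds.$$
Only $O(\varepsilon^{-d})$ bonds contribute. Lemma 3.5 and the Cauchy–Schwarz inequality therefore give
$$|\mathcal B_\varepsilon(J,F)|\le C\|J\|_{\mathbb L}\|F\|.\tag{3.4}$$
This bound is critical: it gives boundedness but no smallness. Combined with Lemma 3.4, however, it shows that the limit depends only on the profile.

**Lemma 3.6 (Gluing II).** *For every $J\in\mathbb L$ and $\gamma>0$ there is a constant $C_{J,\gamma}$ such that every sequence with bounded energy and profile $u$ satisfies*
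$$\limsup_{\varepsilon\downarrow0}|\mathcal B_\varepsilon(J,F_\varepsilon)|\le\gamma\limsup_{\varepsilon\downarrow0}\|F_\varepsilon\|+C_{J,\gamma}\|u\|_{L^2}.$$
*The constant does not depend on the energy bound.*

These lemmas yield the $\Gamma$-convergence of $E_\varepsilon$. Define $E_{\rm hom}(u)=\int|\sigma^{1/2}\nabla u|^2$ if the distribution $\sigma^{1/2}\nabla u$ lies in $L^2$, and $E_{\rm hom}(u)=\infty$ otherwise.

**Proposition 3.7 (Lower bound).** *If $(F_\varepsilon)$ has profile $u$, then $\liminf E_\varepsilon(F_\varepsilon)\ge E_{\rm hom}(u)$.*

For a tuple $\mathbf f=(f_1,\dots,f_d)$ of local functions, let $\sigma^{\mathbf f}$ be the Gram matrix of the vectors $j_{e_k}+\Gamma f_k$ in $\mathbb L$.

**Proposition 3.8 (Recovery sequence).** *The matrix $\sigma^{\mathbf f}$ can be made arbitrarily close to $\sigma$. For $g\in\mathcal S$ put*
$$F^{\mathbf f}_\varepsilon=Y_\varepsilon(g)+\varepsilon\sum_kY_\varepsilon(f_k,\partial_kg).$$
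*Then $\|F^{\mathbf f}_\varepsilon-Y_\varepsilon(g)\|\to0$ and $\sup_b\|\nabla_bF_\varepsilon^{\mathbf f}\|_\infty\to0$. The functions $\varepsilon^{-2}\sum_b(D_bF^{\mathbf f}_\varepsilon)^2$ are uniformly bounded and converge in $L^1(\mu)$ to $\int\nabla g\cdot\sigma^{\mathbf f}\nabla g$.*

The two propositions give convergence of resolvents, from which we obtain the martingale problem for $Y$.

## 4 Proofs

### 4.1 Conserved quantities: Lemma 3.4

Let $\mathcal H$ be the Hilbert space obtained from the local functions with the form $\langle\!\langle\cdot,\cdot\rangle\!\rangle$. Constants vanish in $\mathcal H$, and $\tau_xf=f$ there. Let $\mathcal V$ be the span of all $D_b^*q$ with $q$ local. The functional $\Lambda_0=\langle\!\langle\cdot,\eta_0\rangle\!\rangle$ vanishes on $\mathcal V$, since $\sum_xD_b\eta_x=0$. In Steps 1–3 we show that every $\Lambda\in\mathcal H^*$ vanishing on $\mathcal V$ is a multiple of $\Lambda_0$. We use three observations.

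(i) Let $T_1,\dots,T_k$ be operators of the form $D_b$, $\nabla_b$ or $\pi_x-1$. Suppose that a local $f$ is orthogonal in $L^2(\mu)$ to all local functions in $\bigcap_j\ker T_j$. Then $f=\sum_jT_j^*q_j$ with local $q_j$. This is linear algebra in the finite-dimensional space of functions of a large box, which all $T_j$ and $T_j^*$ preserve.

(ii) Suppose that the functions $f_n$ are uniformly bounded, depend only on $B_{2n}$, and satisfy $n^d\,\mathbb E|f_n|\to0$. Then $f_n\to0$ in $\mathcal H$. Indeed, splitting the sum at $|x|=8n$ and using Lemma 3.3(b) gives
$$\langle\!\langle f_n,f_n\rangle\!\rangle\le Cn^d\,\mathbb E|f_n|+Cn^{2d-\alpha}.$$

(iii) For local $f,f'$, the products $\bar f\,\tau_y\bar f'$ tend to zero weakly in $\mathcal H$ as $|y|\to\infty$. They depend on a bounded number of sites, so they are bounded in $\mathcal H$ by Lemma 3.3(b). Moreover, one of the points $0,x,y$ has distance at least $\frac12\max(|x|,|y|)$ from the other two. Hence, for local $f''$,
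$$\sum_x\big|\mathbb E[\bar f\,\tau_y\bar f'\,\tau_x\bar f'']\big|\le C\sum_x\max(|x|,|y|)^{-\alpha}\to0.$$
It follows that
$$\Lambda(f\,\tau_yf')\to\Lambda(f)\,\mathbb Ef'+\Lambda(f')\,\mathbb Ef\qquad(|y|\to\infty).\tag{4.1}$$

*Step 1. Removal of the degeneracy.* We claim that $\Lambda(\nabla_b^*q)=0$ for all $b$ and all local $q$. We may take $b=b_i$.

If a local $F$ satisfies $D_{b'}F=0$ for all $b'\subset B_n$, then $\nabla_bF=0$ on $\{R_i\le n\}$. By (i), $\nabla_b^*(q\mathbf 1_{\{R_i\le n\}})\in\mathcal V$. Assumption 2.2 gives $n^d\mu(R_i>n)\to0$. By (ii), $\nabla_b^*(q\mathbf 1_{\{R_i>n\}})\to0$ in $\mathcal H$. This proves the claim.

*Step 2. Exchange with a distant site.* Put $z_x=(\eta_x-p_x)/p_x$. If $q$ does not depend on $\eta_x$, then
$$\mathbb E[Fqz_x]=\mathbb E\big[q(1-\eta_x)(\pi_xF-F)\big].\tag{4.2}$$
Let $q$ be a local function that does not depend on $\eta_0$, and let $|y|$ be large. By (4.2), the function
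$$qz_0(1-\eta_y)-q(1-\eta_0)z_y$$
is orthogonal to every $F$ that is invariant under exchanging $\eta_0$ and $\eta_y$. This exchange is a product of nearest-neighbour exchanges. By (i) and Step 1, $\Lambda$ vanishes on the displayed function.

Let $|y|\to\infty$ and use (4.1). Since $\mathbb E[qz_0]=\mathbb Ez_0=0$, we find
$$\Lambda(qz_0)=\kappa\,\mathbb E[q(1-\eta_0)],\qquad\kappa:=\Lambda(z_0)/(1-\rho).$$
On the other hand, (4.2) with $F=\eta_x$, summed over $x$, gives $\Lambda_0(qz_0)=\mathbb E[q(1-\eta_0)]$. In particular $\Lambda_0\ne0$, so $\chi>0$.

*Step 3. Identification of $\Lambda$.* Put $\Lambda'=\Lambda-\kappa\Lambda_0$. Every local function with zero conditional mean given $(\eta_y)_{y\ne x}$ has the form $qz_x$, with $q$ local and not depending on $\eta_x$. By Step 2, $\Lambda'$ vanishes on all such functions. In particular it vanishes on $(\pi_x-1)^*q'$ for local $q'$.

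Let $f$ be local and $f_n=\mathbb E_{\mathbb Z^d\setminus B_n}\bar f$. For large $n$, the Markov property shows that $f_n$ depends only on $B_{2n}$. By (i), applied to the flips in $B_n$, we have $\Lambda'(f)=\Lambda'(f_n)$. Lemma 3.3(a) gives $\mathbb E|f_n|\le Cn^{-\alpha}$, so $f_n\to0$ in $\mathcal H$ by (ii). Hence $\Lambda'=0$.

*Step 4. Conclusion.* We have shown that $\mathcal V+\mathbb R\eta_0$ is dense in $\mathcal H$. By Lemma 3.3(c), it suffices to prove the lemma when $a_x^\varepsilon=a(\varepsilon x)$ with $a\in C_c^\infty$, and $f=\eta_0$ or $f=D_b^*q$. The first case is the definition of the profile. In the second case $\langle\!\langle f,\eta_0\rangle\!\rangle=0$, and
$$|\langle F_\varepsilon,Y_\varepsilon(D_b^*q,a)\rangle|\le\varepsilon^{d/2}\|q\|\sum_x|a(\varepsilon x)|\,\|D_{x+b}F_\varepsilon\|\le C\varepsilon E_\varepsilon(F_\varepsilon)^{1/2}\to0.\qquad\square$$

### 4.2 Gluing construction: Lemmas 3.5 and 3.6

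**Proof of Lemma 3.5.** For $y\in K$ and $S\subset K$ put
$$\delta_y(S)=\|\mathbb E_{S\cup\{y\}}F-\mathbb E_{S\setminus\{y\}}F\|^2.$$
This quantity depends only on $S\setminus\{y\}$.

*Step 1. Orthogonality.* Reveal the sites of $K$ in decreasing order of $t_y=h_y+\xi_y$. (Random orderings are used in a similar way in entropy theory [14].) Orthogonality of the martingale increments gives $\sum_y\delta_y(S_{t_y})\le\|F\|^2$. The family $(S_s\setminus\{y\})_s$ is independent of $t_y$. Taking expectations, we obtain
$$\sum_{y\in K}\int_{\mathbb R}\varphi(s-h_y)\,\mathbf E\delta_y(S_s)\,ds\le\|F\|^2.\tag{4.3}$$

*Step 2. A local estimate.* Write $N=N_b$. We claim that, for $S\subset K$,
$$\|\mathbb E_SF-\mathbb E_{S\setminus N}F\|^2\le C\sum_{y\in N\cap S}\delta_y(S).\tag{4.4}$$
Let $M=\mathbb E_SF$, and let $M^0$ be $M$ evaluated after emptying $N$. Since $M^0$ depends only on $S\setminus N$, the left side of (4.4) is at most $\|M-M^0\|^2$. Emptying one site at a time, and using that flips are bounded operators, gives
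$$\|M-M^0\|\le C\sum_{y\in N\cap S}\|(\pi_y-1)M\|.$$
Finally, $(\pi_y-1)M=(\pi_y-1)(\mathbb E_SF-\mathbb E_{S\setminus\{y\}}F)$. This proves (4.4).

By (2.1) and the boundedness of $D_b$, we also have
$$\|D_b\mathbb E_SF\|\le C\|\mathbb E_SF-\mathbb E_{S\setminus N}F\|\le C\|\mathbb E_{S\cup N}F-\mathbb E_{S\setminus N}F\|.\tag{4.5}$$

*Step 3. The two sides of the cut.* Put $x=x_b$. For $y\in N$ we have $|h_y-h_x|\le C$, so $\varphi(s-h_y)$ and $\varphi(s-h_x)$ are comparable. We show (3.2) together with
$$\mathbf E\big[\mathbf 1_{\{S_s\text{ cuts }N\}}\|D_b\mathbb E_{S_s}F\|^2\big]\le C\sum_{y\in N\cap K}\varphi(s-h_y)\,\mathbf E\delta_y(S_s),\qquad s>0.\tag{4.6}$$

Suppose first that $s\ge h_x$. Then $\mathbf P(y\in S_s)\le C\varphi(s-h_y)$ for $y\in N$, which gives (3.2). The event $\{y\in S_s\}$ is independent of $\delta_y(S_s)$. So (4.6) follows from (4.4) and the first inequality in (4.5).

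Suppose next that $0<s<h_x$. Then $\varepsilon x\in U$, so $N\subset K$. Moreover,
$$\mathbf P(N\not\subset S_s)\le C\varphi(s-h_x),\qquad\mathbf P(N\subset S_s)\ge1/C.$$
The first bound gives (3.2). Now use both inequalities in (4.5), then (4.4) for the set $S_s\cup N$, and then the independence of $S_s\cap N$ and $S_s\setminus N$. The left side of (4.6) is at most
$$C\varphi(s-h_x)\sum_{y\in N}\mathbf E\delta_y(S_s\cup N).$$
Since
$$\mathbf E\delta_y(S_s\cup N)=\mathbf E[\delta_y(S_s)\mid N\subset S_s]\le C\,\mathbf E\delta_y(S_s),$$
this proves (4.6).

Each site belongs to a bounded number of the sets $N_b$. Integrating (4.6), summing over $b$ and applying (4.3) proves (3.3). $\square$

**Proof of Lemma 3.6.** By (3.4) we may assume that $J$ has local components. Then $f_i=D_{b_i}^*J_i$ is local and centred. We have
$$\mathcal B_\varepsilon(J,F)=\Big\langle F,\varepsilon^{d/2}\sum_b\Phi_b\Big\rangle,\qquad\Phi_b=\mathbf E\int_0^\infty\mathbf 1_{\{S_s\text{ cuts }N_b\}}\,\mathbb E_{S_s}[D_b^*J_b]\,ds.$$
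Define $\Phi_b^n$ in the same way, with $\mathbb E_{S_s\cap(x_b+B_n)}$ in place of $\mathbb E_{S_s}$.

*Step 1. Reduction to local functions.* By (3.2), all these functions are uniformly bounded. They are centred, and Lemma 3.3(a) gives $\mathbb E|\Phi_b-\Phi_b^n|\le Cn^{-\alpha}$, uniformly in $b$ and $\varepsilon$.

Put $\Psi_b=\Phi_b-\Phi^n_b$. For every $k\ge1$, the function $\Phi_b^k-\Phi_b^{\min(k,n)}$ depends only on $x_b+B_k$ and lies within $Ck^{-\alpha}$ of $\Psi_b$ in $L^1(\mu)$. For two distant bonds take $k=\lfloor|x_b-x_{b'}|/3\rfloor$ and apply Lemma 3.3(b). This yields
$$|\langle\Psi_b,\Psi_{b'}\rangle|\le C\min\big\{n^{-\alpha},(1+|x_b-x_{b'}|)^{d-\alpha}\big\}.$$
Only $O(\varepsilon^{-d})$ of the $\Psi_b$ are nonzero, and $\alpha>2d$. We can therefore fix $n\ge r$ such that $\|\varepsilon^{d/2}\sum_b\Psi_b\|\le\gamma$ for all small $\varepsilon$.

*Step 2. Two-scale limit.* We can write
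$$\sum_b\Phi_b^n=\sum_{i=1}^d\ \sum_{\substack{\Delta\subset B_n\\ \Delta\text{ cuts }B_r}}\ \sum_xw^\varepsilon_\Delta(x)\,\tau_x\mathbb E_\Delta f_i,$$
where
$$w^\varepsilon_\Delta(x)=\int_0^\infty\mathbf P\big(S_s\cap(x+B_n)=x+\Delta\big)\,ds.$$
By (3.2), the step functions $X\mapsto w^\varepsilon_\Delta(\lfloor X/\varepsilon\rfloor)$ are uniformly bounded. Their supports lie in a fixed bounded set. We check that they converge almost everywhere.

Let $X\in U$ and $x=\lfloor X/\varepsilon\rfloor$. Then $h_x\to\infty$, and $h_{x+y}-h_x\to\nabla g(X)\cdot y$ for $y\in B_n$. After the substitution $s=h_x+t$, the integrand converges pointwise and is dominated by $C\varphi(t)$. If instead $X\notin\overline U\cup\partial U'$, then $w_\Delta^\varepsilon(\lfloor X/\varepsilon\rfloor)$ is constant for small $\varepsilon$.

The step functions thus converge in $L^2(\mathbb R^d)$ to limits $w_\Delta$. Lemma 3.4 gives
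$$\Big\langle F_\varepsilon,\varepsilon^{d/2}\sum_b\Phi_b^n\Big\rangle\to\sum_{i,\Delta}\langle\!\langle\mathbb E_\Delta f_i,\eta_0\rangle\!\rangle\int uw_\Delta.$$
The right side is at most $C_{J,\gamma}\|u\|_{L^2}$ in absolute value. Together with Step 1, this proves the lemma. $\square$

### 4.3 Recovery sequence: Proposition 3.8

Let $\mathbb L_0$ be the closure of $\{\Gamma f:f\text{ local}\}$, and let $J^k$ be the orthogonal projection of $j_{e_k}$ onto $\mathbb L_0^\perp$. By (2.2),
$$\langle J^k,J^l\rangle_{\mathbb L}=\langle J^k,j_{e_l}\rangle_{\mathbb L}=\sigma_{kl}.\tag{4.7}$$
We can choose $j_{e_k}+\Gamma f_k$ arbitrarily close to $J^k$, which proves the first assertion.

Lemma 3.3(c) gives $\|F_\varepsilon^{\mathbf f}-Y_\varepsilon(g)\|=O(\varepsilon)$. Taylor's formula gives $\|\nabla_bF^{\mathbf f}_\varepsilon\|_\infty\le C\varepsilon^{1+d/2}$. It also gives, uniformly in $\eta$,
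$$\varepsilon^{-1-d/2}D_bF^{\mathbf f}_\varepsilon=\sum_k\partial_kg(\varepsilon x_b)\,(j_{e_k}+\Gamma f_k)_b+O\big(\varepsilon(1+|\varepsilon x_b|)^{-d-1}\big).\tag{4.8}$$
Square (4.8), multiply by $\varepsilon^d$ and sum over $b$. The result is uniformly bounded. Up to an error $O(\varepsilon)$, it is a finite sum of weighted spatial averages of local functions. Its mean tends to $\int\nabla g\cdot\sigma^{\mathbf f}\nabla g$, and its variance tends to zero by Lemma 3.3(c). $\square$

### 4.4 Lower bound: Proposition 3.7

After passing to a subsequence, we may assume that the energy is bounded. For $J\in\mathbb L_0^\perp$ and $g\in C_c^\infty(\mathbb R^d)$ put
$$\mathcal T_\varepsilon(F)=\varepsilon^{d/2-1}\sum_bg(\varepsilon x_b)\langle J_b,D_bF\rangle.$$
The main task is to prove
$$\mathcal T_\varepsilon(F_\varepsilon)\to-\int u(X)\,\langle J,j_{\nabla g(X)}\rangle_{\mathbb L}\,dX.\tag{4.9}$$
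By adding and subtracting a large bump function, we can write any $g$ as a difference of two nonnegative test functions whose positivity sets are open balls. So we may assume that $g$ is as in the gluing construction.

*Step 1. A competitor in the cell formula.* For $F\in L^2(\mu)$ define
$$G=\mathbf E\int_0^\infty(\mathbb E_{S_s}F-\mathbb EF)\,ds.$$
This is a local function, since it depends only on $K$. Therefore
$$\sum_b\langle J_b,D_bG\rangle=\langle J,\Gamma G\rangle_{\mathbb L}=0.$$
Splitting according to (2.1), we obtain
$$\varepsilon^{d/2-1}\sum_b\langle\widetilde J_b,D_bF\rangle+\mathcal B_\varepsilon(J,F)=0,\qquad\widetilde J_b:=\varepsilon\,\mathbf E\int_0^\infty\mathbf 1_{\{N_b\subset S_s\}}\mathbb E_{S_s}J_b\,ds.\tag{4.10}$$

*Step 2. The bulk term.* We claim that $\sup_b\|\widetilde J_b-g(\varepsilon x_b)J_b\|\to0$. Let $b=x+b_i$ and fix $n\ge r$.

The levels $s>h_x$ contribute at most $C\varepsilon\|J_i\|$ to $\|\widetilde J_b\|$, because $\mathbf P(x\in S_s)\le\varphi(s-h_x)$ there. For the remaining levels, note that for small $\varepsilon$
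$$\int_0^{h_x}\mathbf P(x+B_n\not\subset S_s)\,ds\le C_n.$$
If $x+B_n\subset S_s$, then $\|\mathbb E_{S_s}J_b-J_b\|\le\|\mathbb E_{B_n}J_i-J_i\|$. Since $\varepsilon h_x=g(\varepsilon x)$, we conclude that
$$\|\widetilde J_b-g(\varepsilon x)J_b\|\le\|g\|_\infty\|\mathbb E_{B_n}J_i-J_i\|+C_n\varepsilon\|J_i\|.$$
Letting $\varepsilon\downarrow0$ and then $n\to\infty$ proves the claim.

Both $\widetilde J_b$ and $g(\varepsilon x_b)$ vanish unless $x_b\in K$. By the Cauchy–Schwarz inequality, (4.10) now gives
$$|\mathcal T_\varepsilon(F)+\mathcal B_\varepsilon(J,F)|\le o(1)\,E_\varepsilon(F)^{1/2},\tag{4.11}$$
where $o(1)$ does not depend on $F$.

*Step 3. Proof of (4.9).* Let $v\in C_c^\infty(\mathbb R^d)$. By (4.8) with $\mathbf f=0$,
$$\mathcal T_\varepsilon(Y_\varepsilon(v))\to\int g\,\langle J,j_{\nabla v}\rangle_{\mathbb L}=-\int v\,\langle J,j_{\nabla g}\rangle_{\mathbb L}.$$
The sequence $F_\varepsilon-Y_\varepsilon(v)$ has bounded energy and profile $u-v$. By (4.11) and Lemma 3.6,
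$$\limsup_{\varepsilon\downarrow0}|\mathcal T_\varepsilon(F_\varepsilon-Y_\varepsilon(v))|\le\gamma\Big(\sup_\varepsilon\|F_\varepsilon\|+\chi^{1/2}\|v\|_{L^2}\Big)+C_{J,\gamma}\|u-v\|_{L^2}.$$
Let $v\to u$ in $L^2$ and then $\gamma\downarrow0$. This proves (4.9).

*Step 4. Duality.* Let $\mathbf g=(g_1,\dots,g_d)\in C_c^\infty(\mathbb R^d,\mathbb R^d)$ and $V_b=\varepsilon^{d/2}\sum_kg_k(\varepsilon x_b)J^k_b$. Then
$$E_\varepsilon(F_\varepsilon)\ge2\varepsilon^{-1}\sum_b\langle V_b,D_bF_\varepsilon\rangle-\sum_b\|V_b\|^2.$$
By (4.7) and (4.9), the right side converges to
$$-2\int u\,\nabla\cdot(\sigma\mathbf g)-\int\mathbf g\cdot\sigma\mathbf g.$$
The supremum of this expression over $\mathbf g$ is $E_{\rm hom}(u)$. $\square$

### 4.5 Convergence of the fluctuation field: Theorem 3.1

Fix $g\in\mathcal S$. For a function $F$ on $\Omega$ write $F(t)=F(\eta(t/\varepsilon^2))$. If $F$ lies in the domain of the Feller generator, then
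$$M_t[F]=F(t)-F(0)-\int_0^t\varepsilon^{-2}(LF)(s)\,ds$$
is a martingale with second moment $2tE_\varepsilon(F)$. We use the maximal inequality of Kipnis and Varadhan for stationary reversible processes ([16]; see also [15, Appendix 1]):
$$\mathbb P\Big(\sup_{t\le T}|F(t)|>\lambda\Big)\le\frac C\lambda\big(\|F\|^2+TE_\varepsilon(F)\big)^{1/2}.\tag{4.12}$$
The domain contains all continuous $F$ with $\sum_x\|\pi_xF-F\|_\infty<\infty$ [19]. In particular it contains $F_\varepsilon^{\mathbf f}$.

*Step 1. Resolvents.* Put $v=g-Ag$ and $F_\varepsilon=(1-\varepsilon^{-2}L)^{-1}Y_\varepsilon(v)$. Define
$$Q_\varepsilon(F)=\|F\|^2+E_\varepsilon(F),\qquad I_\varepsilon(F)=Q_\varepsilon(F)-2\langle F,Y_\varepsilon(v)\rangle.$$
The resolvent equation gives $Q_\varepsilon(F_\varepsilon)\le\|Y_\varepsilon(v)\|^2$ and
$$Q_\varepsilon(F_\varepsilon^{\mathbf f}-F_\varepsilon)=I_\varepsilon(F^{\mathbf f}_\varepsilon)-I_\varepsilon(F_\varepsilon).$$
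The functional $I(u)=\chi\int u^2+E_{\rm hom}(u)-2\chi\int uv$ is minimized at $u=g$. Applying (3.1) and Proposition 3.7 along subsequences with a profile, we get $\liminf I_\varepsilon(F_\varepsilon)\ge I(g)$. Proposition 3.8 gives the limit of $I_\varepsilon(F_\varepsilon^{\mathbf f})$. Hence
$$\limsup_{\varepsilon\downarrow0}Q_\varepsilon(F_\varepsilon^{\mathbf f}-F_\varepsilon)\le\int\nabla g\cdot(\sigma^{\mathbf f}-\sigma)\nabla g.\tag{4.13}$$

*Step 2. The corrector is small, uniformly in time.* Let $H_\varepsilon=F^{\mathbf f}_\varepsilon-Y_\varepsilon(g)$. Apply Proposition 3.8 to $\mathbf f$ and to $0$. It shows that $\|H_\varepsilon\|\to0$, that the jumps of $H_\varepsilon$ tend to zero uniformly, and that $\varepsilon^{-2}\sum_b(D_bH_\varepsilon)^2\le C$. For $\lambda>0$ and small $\varepsilon$, therefore,
$$E_\varepsilon\big((|H_\varepsilon|-\lambda)_+\big)\le C\mu(|H_\varepsilon|>\lambda/2)\to0.$$
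Applying (4.12) to $(|H_\varepsilon|-\lambda)_+$ shows that $\sup_{t\le T}|H_\varepsilon(t)|\to0$ in probability.

*Step 3. Martingale approximation.* Put
$$W_t^\varepsilon(g)=Y_t^\varepsilon(g)-Y_0^\varepsilon(g)-\int_0^tY_s^\varepsilon(Ag)\,ds,\qquad Z_\varepsilon=F_\varepsilon-Y_\varepsilon(g).$$
Since $\varepsilon^{-2}LF_\varepsilon=Z_\varepsilon+Y_\varepsilon(Ag)$, we have
$$W_t^\varepsilon(g)-M_t[F_\varepsilon^{\mathbf f}]=M_t[F_\varepsilon-F_\varepsilon^{\mathbf f}]-Z_\varepsilon(t)+Z_\varepsilon(0)+\int_0^tZ_\varepsilon(s)\,ds.$$
Here $Z_\varepsilon=(F_\varepsilon-F_\varepsilon^{\mathbf f})+H_\varepsilon$. Let $\varepsilon\downarrow0$ and then $\sigma^{\mathbf f}\to\sigma$. By Doob's inequality, (4.12), (4.13) and Step 2, the right side tends to zero in probability, uniformly on $[0,T]$.

The jumps of $M[F^{\mathbf f}_\varepsilon]$ tend to zero uniformly. Its predictable quadratic variation has time derivative $2\varepsilon^{-2}\sum_b(D_bF_\varepsilon^{\mathbf f})^2(t)$. By Proposition 3.8 and stationarity, this derivative is bounded and converges in $L^1$ to $2\int\nabla g\cdot\sigma^{\mathbf f}\nabla g$. The martingale functional central limit theorem therefore applies. We conclude that $W^\varepsilon(g)$ converges in law to a Brownian motion with variance $2E_{\rm hom}(g)$ per unit time.

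Itô's formula for $\exp(i\theta M[F_\varepsilon^{\mathbf f}])$, followed by the same approximation, also gives for $s<t$
$$\mathbb E\Big[e^{i\theta(W^\varepsilon_t(g)-W^\varepsilon_s(g))}\,\Big|\,\eta(s'),\ s'\le s/\varepsilon^2\Big]\to e^{-\theta^2(t-s)E_{\rm hom}(g)}\quad\text{in }L^1.\tag{4.14}$$

*Step 4. Conclusion.* The process $\int_0^tY^\varepsilon_s(Ag)\,ds$ is tight in $C[0,T]$, since its $H^1(0,T)$ norm has bounded second moment. By Step 3, $Y^\varepsilon(g)$ is tight and its limit points are continuous. Mitoma's theorem [22] states that tightness for each $g\in\mathcal S$ implies tightness in $D([0,T],\mathcal S')$.

Let $Y$ be a limit point. By (4.14), for each $g$ the process
$$Y_t(g)-Y_0(g)-\int_0^tY_s(Ag)\,ds$$
is a Brownian motion in the filtration of $Y$, with variance $2E_{\rm hom}(g)$ per unit time. This is the martingale problem of Holley and Stroock ([13]; see also [15, Chapter 11]). It determines the transition law: given the past up to time $s$, the variable $Y_t(g)$ is Gaussian with mean $Y_s(e^{(t-s)A}g)$ and variance
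$$2\int_0^{t-s}E_{\rm hom}(e^{s'A}g)\,ds'=\chi\|g\|_{L^2}^2-\chi\|e^{(t-s)A}g\|_{L^2}^2.$$
By Lemma 3.3(d), $Y_0$ is white noise of variance $\chi$. Hence $Y$ is the process in the theorem. $\square$

### 4.6 Kob–Andersen models: Corollary 3.2(a)

Product measures satisfy Assumption 2.1 trivially. We verify Assumption 2.2 using the frames of Toninelli, Biroli and Fisher [28]. It suffices to treat $m=d$, the strongest constraint.

Let $Q\subset\mathbb Z^d$ be a box with all sides at least three. Call an exchange on $b\subset Q$ *legal* if each end of $b$ has at least $d-1$ empty neighbours in $Q\setminus b$. For $d=1$ every exchange is legal. Legal exchanges can be reversed.

A configuration on $Q$ is *framed* if the inner boundary of $Q$ is empty. It is *frameable* if legal exchanges lead to a framed configuration. A *slice* is a cross-section of $Q$ perpendicular to an axis, regarded as a box of dimension $d-1$.

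*Step 1. Two moves.* Let $d\ge2$. If a slice is adjacent to an empty slice, each of its sites has an extra empty neighbour. Every exchange in it that is legal in dimension $d-1$ is then legal in $Q$.

Next, an empty slice can be swapped with an adjacent framed slice. Denote their sites by $(z,0)$ and $(z,1)$, respectively. Exchange $(z,0)$ and $(z,1)$ for the interior points $z$, in increasing lexicographic order. When $z$ is treated, the sites $(z+e_j,0)$ and $(z-e_j,1)$, $j\le d-1$, are empty. So each exchange is legal.

*Step 2. Frameable configurations with the same number of particles communicate.* It suffices to exchange two neighbouring interior sites of a framed configuration. We use induction on $d$; the case $d=1$ is clear.

Choose a slice containing both sites. All parallel slices are framed, and the two extreme ones are empty. By Step 1 we can move an empty slice next to the chosen one. We then perform the exchange using the induction hypothesis, and move the empty slice back.

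*Step 3. Large boxes are frameable.* Let $q_d(n)$ be the largest probability that a box with sides in $\{n,n+1\}$ is not frameable. We claim that $q_d(n)$ decays faster than every power of $n$. For $d=1$ this holds because two vacancies suffice.

Assume the claim for $d-1$. If a frameable slice is attached to a face of a frameable box, the enlarged box is frameable. Indeed, by Step 1 we can frame the box, then frame the new slice, and then swap it with the adjacent empty face.

A cube of side $k$ inside a box with sides in $\{n,n+1\}$ can be grown to that box by attaching, for each $j\ge k$, at most $d$ slices with sides in $\{j,j+1\}$. The probability that one of these slices is not frameable is at most
$$\vartheta(k):=d\sum_{j\ge k}q_{d-1}(j).$$
Choose $k_0\ge3$ with $\vartheta(k_0)\le\frac12$. Growing from an empty cube of side $k_0$ shows that every larger cube is frameable with probability at least $\kappa_0=\frac12(1-\rho)^{k_0^d}$.

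For large $n$, take $k=\lfloor\sqrt n\rfloor$ disjoint cubes of side $k$ in the given box, and fix a growth sequence for each. Then
$$q_d(n)\le(1-\kappa_0)^k+k\,\vartheta(k),$$
which proves the claim.

If both $\eta$ and $\eta^{b_i}$ are frameable in $B_n$, then $R_i\le n$ by Step 2. Hence $\mu(R_i>n)\le2q_d(2n+1)$, and all moments of $R_i$ are finite. $\square$

### 4.7 The Ising model: Corollary 3.2(b)

Assumption 2.2 holds because the rates are positive. By spin reversal, it suffices to check Assumption 2.1 for $\mu=\mu^+_{\beta,h}$ with $h\ge0$. We use the following known result:
$$0\le\operatorname{Cov}_\mu(s_0,s_y)\le Ce^{-|y|/C}\qquad\text{if }(\beta,h)\ne(\beta_c,0).\tag{4.15}$$
It is proved in [18] for $h>0$ and in [1] for $h=0$, $\beta<\beta_c$. For $h=0$, $\beta>\beta_c$, see [5] when $d=2$ and [8] when $d\ge3$.

*Step 1. Reduction to the magnetization.* Let $\nu_n$ be the Ising measure on $B_n$ with plus boundary condition. For $S\subset\mathbb Z^d$ put
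$$\psi(\eta)=\nu_n(\eta_0\mid\eta_x,\ x\in S\cap B_n).$$
By the FKG inequality, $\psi$ is increasing, $\psi\ge\mathbb E_S\eta_0$ almost surely, and $\mathbb E\psi\le\nu_n(\psi)=\nu_n(\eta_0)$. Since $\psi$ depends only on $S\cap B_n$,
$$\mathbb E|\mathbb E_S\eta_0-\mathbb E_{S\cap B_n}\eta_0|\le2\,\mathbb E|\psi-\mathbb E_S\eta_0|\le\nu_n(s_0)-\mathbb Es_0.$$

*Step 2. Decay of the boundary effect.* In a large box with plus boundary condition, add a field $t$ on the inner boundary $\partial B_n$. For $t=4d\beta$, the effective fields on $B_n$ are at least those of $\nu_n$, whatever the spins outside $B_n$. The resulting expectation of $s_0$ is therefore at least $\nu_n(s_0)$.

By the GHS inequality, this expectation is concave in $t\ge0$. We bound it by its tangent at $t=0$ and let the large box increase to $\mathbb Z^d$. This gives
$$\nu_n(s_0)-\mathbb Es_0\le4d\beta\sum_{y\in\partial B_n}\operatorname{Cov}_\mu(s_0,s_y).$$
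By (4.15), Assumption 2.1 holds with exponential decay. $\square$

## Appendix A. Proof of Lemma 3.3

(a) Enumerate $\Delta=\{x_1,\dots,x_k\}$ and put $\Delta_j=\{x_1,\dots,x_{j-1}\}$. Couple the two conditional laws on $\Delta$ one site at a time. Their mean total variation distance is then at most
$$\sum_j\mathbb E\big|\mathbb E_{S'\cup\Delta_j}\eta_{x_j}-\mathbb E_{S\cup\Delta_j}\eta_{x_j}\big|.$$
The sets $S'\cup\Delta_j$ and $S\cup\Delta_j$ agree in $x_j+B_n$. By Assumption 2.1, each term is at most $2Cn^{-\alpha}$.

(b) Apply (a) with $S=\emptyset$.

(c) By (b), the covariances of local functions are absolutely summable. The bound follows from Young's inequality, and the limit from dominated convergence.

(d) By (c) we may assume that $g$ has compact support. Choose $d/\alpha<\theta'<\theta<\frac12$. Divide the lattice into cubes of side $\lfloor\varepsilon^{-\theta}\rfloor$, separated by corridors of width $\lfloor\varepsilon^{-\theta'}\rfloor$. By (c), the corridors contribute $o(1)$ to $Y_\varepsilon(g)$ in $L^2(\mu)$.

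By (b), the characteristic function of the sum over the cubes factorizes, up to an error $O(\varepsilon^{\alpha\theta'-d})=o(1)$. Each cube contributes a centred variable bounded by $C\varepsilon^{d/2-\theta d}=o(1)$. Since the covariances are summable, the variances of these variables add up to $\chi\int g^2+o(1)$. Lindeberg's theorem completes the proof. $\square$

## References

1. M. Aizenman, D. Barsky, R. Fernández, *The phase transition in a general class of Ising-type models is sharp*, J. Stat. Phys. 47 (1987).
2. O. Blondel, C. Toninelli, *Kinetically constrained lattice gases: tagged particle diffusion*, Ann. Inst. H. Poincaré Probab. Stat. 54 (2018).
3. N. Cancrini, F. Cesi, F. Martinelli, *The spectral gap for the Kawasaki dynamics at low temperature*, J. Stat. Phys. 95 (1999).
4. C.-C. Chang, *Equilibrium fluctuations of nongradient reversible particle systems*, in Nonlinear Stochastic PDEs, IMA Vol. Math. Appl. 77, Springer, 1996.
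5. J. Chayes, L. Chayes, R. Schonmann, *Exponential decay of connectivities in the two-dimensional Ising model*, J. Stat. Phys. 49 (1987).
6. E. De Giorgi, *Sulla convergenza di alcune successioni d'integrali del tipo dell'area*, Rend. Mat. 8 (1975).
7. A. De Masi, E. Presutti, H. Spohn, W. Wick, *Asymptotic equivalence of fluctuation fields for reversible exclusion processes with speed change*, Ann. Probab. 14 (1986).
8. H. Duminil-Copin, S. Goswami, A. Raoufi, *Exponential decay of truncated correlations for the Ising model in any dimension for all but the critical temperature*, Comm. Math. Phys. 374 (2020).
9. T. Funaki, *Equilibrium fluctuations for lattice gas*, in Itô's Stochastic Calculus and Probability Theory, Springer, 1996.
10. T. Funaki, C. Gu, H. Wang, *Quantitative homogenization and hydrodynamic limit of non-gradient exclusion process*, arXiv preprint, 2024.
11. P. Gonçalves, C. Landim, C. Toninelli, *Hydrodynamic limit for a particle system with degenerate rates*, Ann. Inst. H. Poincaré Probab. Stat. 45 (2009).
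12. C. Gu, J.-C. Mourrat, M. Nitzschner, *Quantitative equilibrium fluctuations for interacting particle systems*, arXiv preprint, 2024.
13. R. Holley, D. Stroock, *Generalized Ornstein–Uhlenbeck processes and infinite particle branching Brownian motions*, Publ. RIMS 14 (1978).
14. J. Kieffer, *A generalized Shannon–McMillan theorem for the action of an amenable group on a probability space*, Ann. Probab. 3 (1975).
15. C. Kipnis, C. Landim, *Scaling Limits of Interacting Particle Systems*, Springer, 1999.
16. C. Kipnis, S. R. S. Varadhan, *Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions*, Comm. Math. Phys. 104 (1986).
17. W. Kob, H. C. Andersen, *Kinetic lattice-gas model of cage effects in high-density liquids and a test of mode-coupling theory of the ideal-glass transition*, Phys. Rev. E 48 (1993).
18. J. Lebowitz, O. Penrose, *On the exponential decay of correlation functions*, Comm. Math. Phys. 39 (1974).
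19. T. Liggett, *Interacting Particle Systems*, Springer, 1985.
20. S. Lu, *Equilibrium fluctuations of a one-dimensional nongradient Ginzburg–Landau model*, Ann. Probab. 22 (1994).
21. F. Martinelli, A. Shapira, C. Toninelli, *Diffusive scaling of the Kob–Andersen model in $\mathbb Z^d$*, Ann. Inst. H. Poincaré Probab. Stat. 56 (2020).
22. I. Mitoma, *Tightness of probabilities on $C([0,1];\mathcal S')$ and $D([0,1];\mathcal S')$*, Ann. Probab. 11 (1983).
23. S. Neukamm, M. Schäffner, A. Schlömerkemper, *Stochastic homogenization of nonconvex discrete energies with degenerate growth*, SIAM J. Math. Anal. 49 (2017).
24. J. Quastel, *Diffusion of color in the simple exclusion process*, Comm. Pure Appl. Math. 45 (1992).
25. A. Shapira, *Hydrodynamic limit for the Kob–Andersen model*, Ann. Appl. Probab. 33 (2023).
26. H. Spohn, *Large Scale Dynamics of Interacting Particles*, Springer, 1991.
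27. H. Spohn, H.-T. Yau, *Bulk diffusivity of lattice gases close to criticality*, J. Stat. Phys. 79 (1995).
28. C. Toninelli, G. Biroli, D. S. Fisher, *Cooperative behavior of kinetically constrained lattice gas models of glassy dynamics*, J. Stat. Phys. 120 (2005).
29. S. R. S. Varadhan, *Nonlinear diffusion limit for a system with nearest neighbor interactions II*, Pitman Res. Notes Math. Ser. 283, 1993.
30. S. R. S. Varadhan, H.-T. Yau, *Diffusive limit of lattice gas with mixing conditions*, Asian J. Math. 1 (1997).
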